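# Minimal Sets of Random Dynamical Systems of Polynomial Automorphisms on $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact minimal set of a non-elementary group of polynomial automorphisms of $\mathbb C^2$ is finite. The same holds for non-elementary semigroups of volume preserving automorphisms. It follows that a volume preserving random Hénon system is mean stable if and only if it has no finite orbit, so two maps are already enough to send every initial point to infinity almost surely. We also show that a non-elementary group has no bounded invariant open set, and that two loxodromic automorphisms with the same Julia set have a common power.

## 1. Introduction and main results

A volume preserving Hénon map has infinitely many periodic orbits and horseshoes, and it may have Siegel domains. Sumi [Su] showed that generic noise destroys all of them: the system becomes mean stable, and every orbit escapes almost surely. His proof enlarges the support of the noise. It therefore does not decide the behavior of a given system, or of systems with a given number of maps. We settle both questions in the volume preserving case. The answer comes from a theorem on arbitrary non-elementary groups.

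**Definition 1.1.**

1. Let $\mathrm{PA}(\mathbb C^2)$ be the group of polynomial automorphisms of $\mathbb C^2$. An element $f$ is *loxodromic* if it is conjugate to a composition of generalized Hénon maps. We then write $K_f^\pm$ for the sets of points with bounded forward or backward orbit, $K_f=K_f^+\cap K_f^-$ and $J_f=\partial K_f^+\cap\partial K_f^-$. The measure of maximal entropy is $\mu_f$.
2. Loxodromic elements $f,g$ are *independent* if $f^n\ne g^m$ for all nonzero integers $n,m$. A semigroup $G\subset \mathrm{PA}(\mathbb C^2)$ is *non-elementary* if it contains two such elements. It is *non-dissipative* if $|\mathrm{Jac}|\equiv1$ on $G$, or if $|\mathrm{Jac}\,f|>1$ for some loxodromic $f\in G$. A *minimal set* is a set that is minimal among the nonempty compact $L\subset\mathbb C^2$ with $G(L)\subset L$.
3. As in [Su], $X^+$ consists of the maps $(x,y)\mapsto(y+\alpha,p(y)-\beta x)$ with $\beta\neq0$ and $\deg p\ge2$, and $X_1^+$ is the subset where $\beta=1$. A *Hénon system* is a probability measure $\tau$ carried by compositions of boundedly many elements of a compact subset of $X^+$. The semigroup generated by $\operatorname{supp}\tau$ is $G_\tau$.
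4. A Hénon system is *mean stable* if there are open sets $U_1,\dots,U_k\subset\mathbb P^2\setminus\{[1:0:0]\}$, an integer $n$ and a number $c<1$ with the following properties. All compositions of $n$ elements of $\operatorname{supp}\tau$ map $\bigcup U_j$ into one compact subset of $\bigcup U_j$ and are $c$-Lipschitz on each $U_j$. Every $G_\tau$-orbit meets $\bigcup U_j$. The class $\mathcal{MS}$ of [Su] also requires the corresponding property for the inverse maps.

**Theorem 1.2.** *Let $G\subset\mathrm{PA}(\mathbb C^2)$ be a non-elementary group, or a non-elementary non-dissipative semigroup. Then every minimal set of $G$ is finite. Equivalently, the closure of each bounded orbit contains a finite orbit.*

**Theorem 1.3.** *Let $\tau$ be a Hénon system such that $G_\tau$ is non-dissipative. The following are equivalent.*

- *(a) $\tau$ is mean stable.*
- *(b) For every $z\in\mathbb C^2$, the random orbit of $z$ tends to $[0:1:0]$ almost surely.*
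- *(c) $G_\tau$ has no finite orbit in $\mathbb C^2$.*

*Moreover, the following hold.*

1. *A compactly supported $\tau$ on $X_1^+$ belongs to $\mathcal{MS}$ if and only if (c) holds. This is the case whenever $\alpha$ is not constant on $\operatorname{supp}\tau$.*
2. *Fix $m\ge2$, and consider $m$-tuples of compositions of elements of $X^+$ whose factors have prescribed degrees and prescribed Jacobians of modulus one. The tuples giving mean stable systems form an open set of full measure.*

For a group $\Gamma$, let $K(\Gamma)$ be the set of points with bounded $\Gamma$-orbit.

**Theorem 1.4.**

1. *If $\Gamma$ is a non-elementary group, then $K(\Gamma)$ has empty interior.*
2. *Let $f,g$ be loxodromic. If $J_f=J_g$, or $K_f=K_g$, or $\mu_f=\mu_g$, then $f^n=g^m$ for some nonzero integers $n,m$.*

**Remark 1.5.** Theorem 1.2 fails for dissipative semigroups, which may have infinite attracting minimal sets [Su]. We do not prove density of mean stability for a fixed number of dissipative maps. Nor do we exclude an infinite bounded orbit accumulating on a finite one.

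The idea of the proof is as follows. Let $N$ be the set of points near which non-commuting elements of the group approach the identity.

Outside $N$ the random walk is uniformly expanding. There measure rigidity provides real arcs in an infinite invariant set, and the Phragmén–Lindelöf principle forces these arcs to form a closed totally real surface. This contradicts the exactness of $\Omega=dx\wedge dy$.

Inside $N$ we replace group elements by approximate logarithms. The bound on the derived length of solvable Lie algebras of vector fields lets us carry the rank of these logarithms from one scale to all smaller scales. This produces a plane field on the minimal set, and we exclude each possible type of plane.

**Remark 1.6.** We compare these results with earlier work.

1. Nerrière [Ne] proved that stationary measures are invariant for non-dissipative walks on purely loxodromic groups. He used the theorem of Roda [Ro], which builds on [BR, BEFR]. Two kinds of non-atomic measures remained possible: those with zero exponents and those carried by real curves. Theorem 1.2 shows that neither can live on a minimal set. For Markov surfaces see [CDM]. There compact invariant real surfaces do occur.
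2. Theorem 1.4(1) answers the question of Cantat and Dujardin, recalled in [Ne], of whether a non-elementary group can be locally conjugate into $\mathrm{SU}(2)$.
3. Theorem 1.4(2) was known when $f$ and $g$ are simultaneously in Hénon form (see [DF, Du]). Dujardin [Du] treated $\mu_f=\mu_g$ unless both maps are conservative with connected Julia sets. He conjectured that case and left the problem $J_f=J_g$ open.
4. Several tools are borrowed. Iterated commutators come from Ghys [Gh], and the counting argument of Lemma 3.1 follows [HKR]. The logarithms are the interpolating vector fields of [BG, GV]. Uniform expansion is used as in [Ch, CD1]. The proof of Theorem 3.2 uses the Solovay–Kitaev commutator scheme.

Section 2 collects the known results we need and studies minimal sets meeting $N$. Section 3 treats the complement of $N$ and proves the main results.

## 2. Maps close to the identity and plane fields on minimal sets

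A *Schottky group* will mean a finitely generated non-abelian subgroup of $\mathrm{PA}(\mathbb C^2)$ whose nontrivial elements are all loxodromic. We use the following results.

**(F1)** [FM, La, BS] The group $\mathrm{PA}(\mathbb C^2)$ acts on its Bass–Serre tree, and a loxodromic $f$ translates along an axis with ends $f^\pm$. Independent elements have no common end, and the stabilizer of an axis is virtually cyclic. A loxodromic $f$ has finitely many fixed points and no invariant algebraic curve. The set $K_f$ is compact and is the polynomial hull of $\operatorname{supp}\mu_f\subset J_f$.

Thus Schottky groups are free, and each non-elementary group $\Gamma$ contains one with $\mathrm{Jac}\equiv1$. The set $K(\Gamma)=\bigcap_{\gamma}\gamma(K_f)$, for any loxodromic $f\in\Gamma$, is compact and polynomially convex.

**(F2)** [Ne, Theorems 1.2 and 1.3; Ro] Let $\tau$ be finitely supported. Suppose that its support generates a Schottky group and that $\int\log|\mathrm{Jac}|\,d\tau\ge0$. Then every $\tau$-stationary measure $\nu$ is invariant. If $\nu$ is ergodic, hyperbolic and non-atomic, its stable and unstable conditional measures are, in affine coordinates, Haar measures of a real line or of $\mathbb C$. In particular, $\nu$-almost every point lies on two real-analytic arcs in $\operatorname{supp}\nu$ whose tangents are independent over $\mathbb C$.

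**(F3)** [Ab, Theorem B; DF] The common periodic points of two independent elements are not Zariski dense. By (F1), a Schottky group therefore has only finitely many finite orbits.

**(F4)** [CD2, Theorem C] Let $f$ be loxodromic, and let $D$ be a holomorphic disc that meets $K_f^+$ and is not contained in it. Then the boundary of $K_f^+\cap D$ in $D$ is not a smooth curve. We use this only for Theorem 1.4(2).

In this section $\Gamma$ is a Schottky group, and $c,C$ denote positive constants. For a ball $B$ of radius $\rho$, let $\lambda B$ be the concentric ball of radius $\lambda\rho$, and put
$$\Gamma(B,\delta)=\{h\in\Gamma\mid \mathrm{Jac}\,h=1,\ \sup_B|h-\mathrm{id}|\le\delta\rho\}.$$
If $a,b\in\Gamma(B,\delta)$ and $C\delta\le\theta\le1/2$, Cauchy's estimates give
$$[a,b^{\pm1}]\in\Gamma((1-\theta)B,C\delta^2/\theta).\tag{2.1}$$
Set $a_0=a$, $b_0=b$, $a_{j+1}=[a_j,b_j]$ and $b_{j+1}=[a_j,b_j^{-1}]$. By (2.1) there is $\delta_0>0$ such that $a_j,b_j\to\mathrm{id}$ on $\frac12B$ whenever $a,b\in\Gamma(B,\delta_0)$. If $a,b$ do not commute, then neither do $a_j,b_j$, because $\Gamma$ is free.

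**Definition 2.1.** A point belongs to $N(\Gamma)$ if some sequence of non-commuting pairs in $\Gamma$ with Jacobian $1$ converges to the identity uniformly near it.

The set $N(\Gamma)$ is open and invariant. It contains $\frac12B$ as soon as $\Gamma(B,\delta_0)$ contains a non-commuting pair.

When we work on a ball $B$, we use the coordinate in which $B$ is the unit ball, and $\delta$ is small.

**Lemma 2.2.** *Let $h$ be holomorphic on $B$ with $|h-\mathrm{id}|\le\delta$. Put $n=\lfloor\delta^{-1/10}\rfloor$, $U\varphi=\varphi\circ h$ and*
$$\log h=\sum_{k=1}^n\frac{(-1)^{k-1}}k(U-1)^k\,\mathrm{id}.$$
*On $\frac9{10}B$ this vector field is bounded by $2\delta$ and depends on $h$ in a uniformly Lipschitz way. On $\frac34B$ the following hold up to $O(e^{-n})$:*

- *$\exp(\log h)=h$;*
- *$\log(\exp X)=X$ for holomorphic fields $X=O(\delta)$;*
- *$\operatorname{div}\log h=0$ if $\mathrm{Jac}\,h=1$.*

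*Proof.* Cauchy's estimates on $k$ nested balls give $|(U-1)^k\mathrm{id}|\le\delta(Ck\delta)^{k-1}$. With $n$ fixed, the resulting bound persists for maps within $c/n$ of the identity. Since $\log h$ is holomorphic in $h$, it is Lipschitz.

Let $h_s=\mathrm{id}+s(h-\mathrm{id})/\delta$ for $|s|\le c/n$. The formal logarithm of an algebra automorphism is a derivation, so $\exp(\log h_s)-h_s=O(s^{n+1})$. The Schwarz lemma bounds this by $(Cn\delta)^n$ at $s=\delta$. The second identity is proved in the same way.

If $\mathrm{Jac}\,h=1$ and $X=\log h$, then $\int_0^1(\operatorname{div}X)\circ\exp(sX)\,ds=O(e^{-n})$. On $n$ nested balls this averaging operator is $1+O(n\delta)$. The first $n$ terms of the Neumann series give the last assertion. ∎

Up to errors of this size, the logarithm commutes with conjugation by a fixed map and does not depend on the admissible $\delta$ used to define it. We use this without comment.

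We regard holomorphic vector fields as real fields on $\mathbb R^4$, so spans and exterior products are real. Write $j_z^0Y=Y(z)$ and $j^1_zY=(Y(z),DY(z))$.

Fix $m=40$. Let $\sigma_0(Y)=Y$, let $\sigma_{i+1}$ be the bracket of two copies of $\sigma_i$ in disjoint variables, and put $\sigma=\sigma_m$. A *monomial* is an iterated bracket. It is *deep* if it is $\sigma$ evaluated at monomials. For $k\in\{0,1\}$ set
$$\mathcal D(B,\delta)=\{\sigma(\log h_1,\dots,\log h_{2^m})\mid h_i\in\Gamma(B,\delta)\},$$
$$\Delta_{k,r}(B,\delta,z)=\sup\{|j^k_zY_1\wedge\dots\wedge j^k_zY_r|\mid Y_i\in\mathcal D(B,\delta)\}.$$

We shall use the central difference formula
$$p'(0)=\sum_{|i|\le N}c_ip(i)\quad(\deg p\le2N),\qquad c_{-i}=-c_i,\quad|c_i|\le1/|i|.\tag{2.2}$$

**Lemma 2.3.** *Let $2\le\ell\le\delta^{-1/100}$.*

1. *A monomial of length $\ell$ in logarithms of elements of $\Gamma(B,\delta)$ agrees on $\frac14B$, up to $\exp(-\delta^{-1/20})$, with a real combination of logarithms of elements of $\Gamma(\frac12B,\delta^{3/2})$. The coefficients have absolute sum at most $\delta^{-\ell}$.*
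2. *If $a,b\in\Gamma(B,\delta)$, $h\in\{a_m,b_m\}$ and $z\in\frac14B$, then $|h(z)-z|\le C^\ell\max|Y(z)|+\delta^{\ell/2}$. The maximum is over the deep monomials $Y$ of length at most $\ell$ in $\log a$ and $\log b$.*

*Proof.* (1) By the Jacobi identity, at the cost of a factor $2^\ell$, it suffices to treat $[X_1,[X_2,\dots,X_\ell]]$ with $X_i=\log h_i$. For complex $|s_i|\le\delta^{-1/5}$ put
$$g(s)=e^{s_1X_1}\cdots e^{s_{\ell-2}X_{\ell-2}},\qquad k(s)=g(s)\,[e^{s_{\ell-1}X_{\ell-1}},e^{s_\ell X_\ell}]\,g(s)^{-1}.$$
On $\frac12B$ the map $k(s)$ is within $C\delta^{8/5}$ of the identity. Hence $\log k(s)$ is bounded and holomorphic in $s$. Its derivative $\partial_{s_1}\cdots\partial_{s_\ell}$ at $0$ is our monomial, up to sign.

Apply (2.2) in each variable with $N=\lfloor\delta^{-1/15}\rfloor$. The coefficients have absolute sum at most $(2+2\log N)^\ell$, and Cauchy's estimates bound the error by $e^{-N}$. At integer points, Lemma 2.2 allows us to replace $e^{s_iX_i}$ by $h_i^{s_i}$.

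(2) In the word $h$, replace $a,b$ by $e^{s\log a},e^{s\log b}$. The resulting map is bounded for $|s|\le c/\delta$, so its Taylor terms of order greater than $\ell$ contribute at most $(C\delta)^\ell$ at $s=1$.

Applying the Baker–Campbell–Hausdorff formula to each of the $m$ commutator stages writes this map formally as $\exp\sum s^jZ_j$. Here $Z_j$ is a combination of deep monomials of length $j$, with coefficients of absolute sum at most $C^j$. Thus the Taylor coefficient of order $j\le\ell$ at $z$ is a sum of at most $2^j$ terms $(Z_i\varphi)(z)$. Each $d\varphi$ is bounded, by Cauchy's estimates and $C\ell\delta\le1$. The inequality follows. ∎

For a tuple $X$ of $r2^m$ fields, split into $r$ blocks $X^{(i)}$, write $\Theta(X)=\bigwedge_ij_0^k\sigma(X^{(i)})$.

**Lemma 2.4.** *There are $q,C$ and finitely many tuples $w_1,\dots,w_p$ of monomials of length at least $2$ such that*
$$|\Theta(X)|^q\le C\max_i|\Theta(w_i(X))|$$
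*for all tuples $X$ of holomorphic fields bounded by $1$ on $\frac12B$.*

*Proof.* Let $X$ consist of formal vector fields in four variables over $\mathbb C$, generating a Lie algebra $\mathfrak g$. Suppose that $\Theta(w(X))=0$ for every tuple $w$ of monomials of length at least $2$. Then $\dim j_0^k\mathfrak g^{(m+1)}<r$, where $\mathfrak g^{(i)}$ is the derived series.

The subalgebra $\mathfrak h=\mathfrak g^{(m+1)}+\ker j_0^k$ has codimension at most $20$ in $\mathfrak g$. By the realization theorem [Bl], the quotient of $\mathfrak g$ by the largest ideal contained in $\mathfrak h$ embeds in the formal vector fields in at most $20$ variables. This quotient is solvable. A solvable algebra of formal vector fields in $n$ variables has derived length at most $2n$ [MP]. So $\mathfrak g^{(m)}\subset\mathfrak h$, and $\Theta(X)=0$.

Now consider the polynomial ring over $\mathbb Q$ in the countably many Taylor coefficients of $X$. Its quotient by any prime ideal embeds in $\mathbb C$. Hence each coordinate of $\Theta(X)$ lies in the radical of the ideal generated by the coordinates of all the $\Theta(w(X))$. This gives finitely many polynomial identities, and they imply the inequality. ∎

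**Proposition 2.5.** *Let $M$ be a minimal set of $\Gamma$. For each $k$ and $r$, one of the following holds.*

- *(i) There is $\kappa$ such that $\Delta_{k,r}(B,e^{-t},z)\ge\exp(-t^\kappa)$ for all large $t$, all balls $B$ of radius $e^{-t}$ and all $z\in M\cap\frac14B$.*
- *(ii) $\Delta_{k,r}(B,\delta,z)\le\exp(-\delta^{-1/40})$ for all small $\delta$, all balls $B$ and all $z\in M\cap\frac14B$.*

*Proof.* Suppose that (ii) fails. After halving a ball, we find a radius $\rho$, an arbitrarily small $\delta$ and a nonempty open set $U\subset M$ such that, for $z\in U$ and $B=B(z,\rho)$,
$$\Delta_{k,r}(B,\delta,z)\ge\exp(-\delta^{-1/30}).\tag{2.3}$$
The left side is at most $\delta$. So Lemmas 2.4 and 2.3(1) and multilinearity give a universal $q'$ with
$$\Delta_{k,r}(\tfrac12B,\delta^{3/2},z)\ge\Delta_{k,r}(B,\delta,z)^{q'}.$$
For small $\delta$ this implies (2.3) for $(\frac12B,\delta^{3/2})$. By induction, $\Delta_{k,r}(2^{-j}B,\delta_j,z)\ge\exp(-Cq'^j)$, where $\delta_j=\delta^{(3/2)^j}$.

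Given $t$, take the least $j$ with $\delta_j\le e^{-3t}$. Then $j=O(\log t)$, so $2^{-j}\rho\gg e^{-t}$ and $q'^j=t^{O(1)}$. Finitely many translates of $U$ cover $M$. Conjugating by the corresponding elements gives (i). ∎

To show that (i) occurs at all, we use the degrees of the maps.

**Lemma 2.6.** *There is $A$ with the following property. If $h\in\Gamma\setminus\{\mathrm{id}\}$ has word length at most $\ell$ and $D=A^\ell$, then for every $\varepsilon\in(0,1)$ the set $\{z\in K(\Gamma)\mid|h(z)-z|\le\varepsilon\}$ is covered by $D$ balls of radius $D\varepsilon^{1/D}$.*

*Proof.* The group $\Gamma$ acts freely and cocompactly on its minimal subtree. Choose coset representatives of the edges of this subtree equivariantly. The transitions between adjacent edges then form a finite set of affine and elementary maps.

Reading these transitions along the axis of $h$, we conjugate $h$ to a product $h'$ of $O(\ell)$ maps from a fixed finite set. Each factor has the form $(x,y)\mapsto(\beta y+b,\alpha x+p(y))$ with $\deg p\ge2$. The conjugacy is an element of $\Gamma$ of length $O(\ell)$ composed with one of finitely many maps. It is therefore $C^\ell$-bi-Lipschitz on $K(\Gamma)$, and it suffices to treat $h'$.

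If $|h'(z)-z|\le1$, then $|z|\le R$ with $R$ independent of $h$. To see this, apply the next factor at the point of this almost closed orbit where $|y|$ is largest. So $\Phi=h'-\mathrm{id}$ is a branched covering over the unit ball, of degree $d\le C^\ell$.

The polynomial $\prod_{\Phi(x,y)=w}(T-x)$ is holomorphic in $w$ and is bounded by $(2R)^d$ for $|T|\le R$. If $|\Phi(x,y)|\le\varepsilon$, the Schwarz lemma bounds its value at $(T,w)=(x,0)$ by $2(2R)^d\varepsilon$. Thus $x$ is within $C\varepsilon^{1/d}$ of one of $d$ numbers. The same holds for $y$. ∎

For the rest of this section, $M$ is an infinite minimal set of $\Gamma$ that meets $N(\Gamma)$. It has no isolated points.

**Proposition 2.7.** *Alternative (i) holds for $k=0$ and $r=1$.*

*Proof.* Suppose that (ii) holds. Lemma 2.3 with $\ell=\lfloor\delta^{-1/100}\rfloor$ gives the following, for every ball $B$ of radius $\rho$ and all $a,b\in\Gamma(B,\delta)$:
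$$|a_m(z)-z|,\ |b_m(z)-z|\le\rho\exp(-\delta^{-1/100})\qquad(z\in M\cap\tfrac18B).\tag{2.4}$$

Fix a ball $B_0$ centered on $M$ and a non-commuting pair $a,b\in\Gamma(B_0,\delta_0)$. Let $d_j(z)$ be the larger of the displacements of $z$ by $a_j$ and $b_j$. Let $\eta_j$ be the supremum of
$$d_i(z)+\|Da_i(z)-I\|+\|Db_i(z)-I\|$$
over $i\ge j$ and over the points $z\in M\cap\frac14B_0$ with $d_i(z)>0$. Then $0<\eta_j\to0$. For large $j$, the second derivatives of $a_j,b_j$ are at most $1$ on $\frac13B_0$.

*Claim.* For large $j$ we have $\eta_{j+2m+1}\le\exp(-\eta_j^{-1/300})$.

Put $\eta=\eta_j$ and $\varepsilon=\exp(-(3\sqrt\eta)^{-1/100})$. Let $i\ge j$ and $d_{i+2m+1}(z)>0$. Then all earlier displacements of $z$ are positive too.

The maps $a_i,b_i$ lie in $\Gamma(B,3\sqrt\eta)$ for $B=B(z,d_i(z)/\sqrt\eta)$. By (2.4), $d:=d_{i+m}(z)\le\varepsilon$. Now apply (2.4) to $a_{i+m},b_{i+m}$ on $B(z,d/\sqrt\eta)$. We use it at $z$ and at an image $z'\in M$ of $z$ with $|z'-z|=d$. For $h\in\{a_{i+2m},b_{i+2m}\}$ and $e=(z'-z)/d$ we obtain
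$$|h(z)-z|\le\varepsilon,\qquad|Dh(z)e-e|\le3\varepsilon/\sqrt\eta.$$
The stabilizer of $e$ in $\mathrm{SL}_2(\mathbb C)$ is abelian. So the next commutators have $1$-jets at $z$ within $C\varepsilon/\sqrt\eta$ of the identity. This proves the claim.

Thus $1/\eta_j$ grows like a tower of exponentials. In contrast, Lemma 2.6 applies to $a_j$ with $D_j=\exp(C4^j)$.

Start from a large $j$ and a point $z_j\in M\cap\frac18B_0$ with $d=d_j(z_j)>0$. Let $h\in\{a_j,b_j\}$ realize $d$. The points $h^i(z_j)$ with $0\le i\le\eta_j^{-1/4}$ are $d/2$-separated and lie within $2\eta_j^{3/4}$ of $z_j$. There are more than $D_{j+1}$ of them. By Lemma 2.6 one of them, say $z_{j+1}$, satisfies
$$d_{j+1}(z_{j+1})\ge(d/5D_{j+1})^{D_{j+1}}.$$
We continue inductively, and the points stay in $\frac14B_0$. This yields $\log\log(1/d_j(z_j))=O(4^j)$. Since $d_j(z_j)\le\eta_j$, it contradicts the claim. ∎

From now on $\delta=e^{-t}$ with $t\to\infty$. A quantity is *moderate* if it is at most $\exp(t^{O(1)})$. It is *negligible* if it is $O(\exp(-e^{ct}))$ for some $c>0$. All bounds are uniform on $M$.

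**Proposition 2.8.** *There are continuous fields of real subspaces $V(z)\subset\mathbb C^2$ and $W(z)\subset\mathbb C^2\times\mathfrak{sl}_2(\mathbb C)$ on $M$, of constant dimensions, with the following properties. The field $V$ is nonzero and $\Gamma$-invariant, and $W$ projects onto $V$. Moreover:*

1. *Let $B$ have radius $\delta$ and let $z\in M\cap\frac18B$. Every deep monomial of length $t^{O(1)}$ in logarithms of elements of $\Gamma(B,\delta)$ has its $1$-jet at $z$ at negligible distance from $W(z)$. Conversely, each unit vector of $W(z)$ is, up to a negligible error, a combination of jets of elements of $\mathcal D(B,\delta)$ with moderate coefficients.*
2. *If $(v,A),(v',A')\in W(z)$, then $A'v-Av'\in V(z)$. These vectors are not all zero.*

*Proof.* Let $r_k$ be the largest $r$ for which (i) holds. By Proposition 2.7, $r_k\ge1$. Choose $r_k$ elements of $\mathcal D(B(z,\delta),\delta)$ that realize $\Delta_{k,r_k}$ up to a factor $2$. Let $W_t^k(z)$ be the span of their $k$-jets.

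Let $B'$ have radius comparable to $\delta$, with $z\in\frac14B'$, and let $Y\in\mathcal D(B',C\delta)$. Then $Y$ and the chosen fields belong to a common set $\mathcal D(B(z,c\delta),C'\delta)$. By (i) for $r_k$ and (ii) for $r_k+1$, the distance from $j_z^kY$ to $W_t^k(z)$ is negligible.

In particular, $W^k_{t'}(z)$ is negligibly close to $W_t^k(z)$ for $t\le t'\le t+1$. So these spaces converge with negligible error. Call the limits $V(z)$ for $k=0$ and $W(z)$ for $k=1$. The same observation gives continuity when applied at nearby points, and invariance when applied to conjugates.

Together with Lemma 2.3(1) and Cramer's rule, it also gives (1) and shows that $W$ projects onto $V$.

A bracket of two deep monomials is deep, which gives the inclusion in (2). By Lemma 2.4, some such bracket of bounded length has norm at least $\exp(-t^{O(1)})$ at $z$. So the vectors in (2) are not all zero. ∎

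Let $r=\dim V$, and let $P$ be the orthogonal projection onto $V$. By (F2), applied to a symmetric measure, $M$ carries a $\Gamma$-invariant probability measure $\nu$. By minimality, its support is $M$.

**Lemma 2.9.**

1. *If $(0,A)\in W(z)$, then $AV\subset V$ and $\operatorname{tr}(PA)=0$. Consequently, for an orthonormal basis $(e_i)$ of $V$ with lifts $(e_i,A_i)\in W$, the vector*
$$b=(I-P)\sum_iA_ie_i-\sum_i\operatorname{tr}(PA_i)\,e_i$$
*is independent of the choices and is continuous on $M$.*
2. *For every real $C^1$ vector field $Z$,*
$$\int\big(\operatorname{tr}(P\,DZ)+\langle b,Z\rangle\big)\,d\nu=0.\tag{2.5}$$
3. *It is impossible that $V$ is a totally real $2$-plane at every point.*

*Proof.* Take a partition of unity near $M$ by $e^{O(t)}$ functions $\chi$. Each is supported in $\frac1{16}B$ for a ball $B$ of radius $\delta$, and satisfies $|\partial^j\chi|\le C^{j+1}j!^2$ in the coordinate of $B$. Fix one of them. We may assume $\kappa\ge1$.

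Truncate the logarithms of the elements of $\Gamma(B,\delta)$ at degree $t^{2\kappa}$, and choose among the truncations a basis of nearly maximal volume. This gives logarithms $X_1,\dots,X_p$, with $p=t^{O(1)}$, for which (i) still holds with the bound $\exp(-2t^\kappa)$. Let $\mathcal F$ be the indexed family
$$\delta^{-\ell/2}\,\mathrm{ad}X_{a_1}\cdots\mathrm{ad}X_{a_\ell}\,\sigma(X_{b_1},\dots,X_{b_{2^m}}),\qquad0\le\ell\le n:=\lceil t^{2\kappa}\rceil.$$
Its cardinality is moderate. On $\frac12B$, the members with a given $\ell$ have total square norm at most $p^{2^m}\delta^{\ell/2}$. By the Leibniz rule, Proposition 2.8(1) applies to all members.

For $\alpha=(Y_1,\dots,Y_r)\in\mathcal F^r$, put $\Phi_\alpha=Y_1\wedge\dots\wedge Y_r$. In the proof of (3) we use $\Phi_\alpha=\Omega(Y_1,Y_2)$ instead. Let $G=\sum|\Phi_\alpha|^2$. Then $G\ge\exp(-Ct^\kappa)$ on $M\cap\frac18B$.

*Claim.* Let $F$ be a polynomial of bounded degree, with moderate coefficients, in the real coordinates, the members of $\mathcal F$ and their first derivatives. Let $\psi=\chi F$ or $\psi=\chi F/G$. Then $\int Y\psi\,d\nu$ is negligible for every $Y\in\mathcal F$.

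Let $X=X_a=\log h$. Along the flow of $X$, the derivative of a field $Y$ is $[X,Y]+DX\cdot Y$. By the construction of $\mathcal F$, the vector $\Phi=(\Phi_\alpha)$ therefore satisfies a linear differential equation. Its coefficient has norm $O(\delta^{1/2})$, and the members with $\ell=n$ give a forcing term $O(\delta^{n/5})$. The real components of $\Phi$, and the equation, extend holomorphically to complex time.

Hence, for $z\in M\cap\frac18B$, the function $G(e^{sX}z)$ extends to $|s|\le\delta^{-1/4}$ with modulus at least $G(z)/2$.

Expand $Y$ as a sum of products of the $X_a$. It suffices to treat $\int X\psi'\,d\nu$, where $\psi'$ is obtained from $\psi$ by $t^{O(1)}$ derivations. For $z\in M$ and real $|s|\le\delta^{-1/4}/2$, the $j$-th derivative of $\psi'(e^{sX}z)$ is bounded by a moderate multiple of $(C\delta^{1/4})^jj!^2$.

Use (2.2) with $N=\lfloor\delta^{-1/20}\rfloor$, Taylor's formula and Lemma 2.2. We find that $X\psi'=\sum c_i\,\psi'\circ h^i$ on $M$, up to a negligible error. The right side has integral zero. This proves the claim.

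(1) The inclusion $AV\subset V$ follows from Proposition 2.8(2). Suppose that $\operatorname{tr}(PA)\ne0$. Choose a constant $r$-form $\omega$ that is nonzero on $V(z)$. For $Y_0,\dots,Y_r\in\mathcal F$ put
$$\omega_i=(-1)^i\omega(Y_0,\dots,\widehat{Y_i},\dots,Y_r),\qquad u=\sum_iY_i\omega_i.$$
The function $u$ is multilinear in the $1$-jets. At the jets $(0,A),(e_1,A_1),\dots,(e_r,A_r)$ its value is $-\operatorname{tr}(PA)\,\omega(e_1,\dots,e_r)\ne0$. So the sum of $u^2$ over all tuples is at least $\exp(-t^{O(1)})$ on a fixed neighborhood of $z$ in $M$.

On the other hand,
$$\chi u^2=\sum_iY_i(\chi u\omega_i)-\Big(\sum_i\omega_iY_i\Big)(\chi u).$$
The field $\sum\omega_iY_i$ is a contraction of $Y_0\wedge\dots\wedge Y_r$, so it is negligible on $M$. By the claim, $\int\chi u^2d\nu$ is negligible. Summing over all tuples and all $\chi$, we find that the neighborhood has measure zero. This is impossible.

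(2) We may assume that $Z$ is polynomial. Put $\chi_\alpha=|\Phi_\alpha|^2/G$. Where $\Phi_\alpha\neq0$, let $P_\alpha$ be the orthogonal projection onto the span of $\alpha$, and write $P_\alpha Z=\sum f_iY_i$. By Cramer's rule, the claim applies to $\chi\chi_\alpha f_i$.

Make the frame orthonormal at a given point by a constant linear change, and differentiate its Gram matrix. This gives
$$\sum_iY_i(\chi\chi_\alpha f_i)=\chi\chi_\alpha\big(\operatorname{tr}(P_\alpha DZ)+\langle b_\alpha,Z\rangle\big)+d(\chi\chi_\alpha)(P_\alpha Z).$$
Here $b_\alpha$ is defined like $b$, using the jets of this frame.

Let $\varepsilon$ be a negligible bound for the errors in Proposition 2.8(1). At points of $M$ where $|\Phi_\alpha|\ge\varepsilon^{1/100}$, the quantities $P_\alpha-P$ and $b_\alpha-b$ are negligible. At the other points the right side is negligible, because $|d\chi_\alpha|$ and $\chi_\alpha|b_\alpha|$ are at most moderate multiples of $|\Phi_\alpha|$.

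We may thus replace $P_\alpha,b_\alpha$ by $P,b$. Now integrate, sum over $\alpha$ and $\chi$, use $\sum\chi\chi_\alpha=1$, and let $t\to\infty$.

(3) Let $E=x\,\partial_x$, a holomorphic field of divergence $1$. Where $\Omega(Y_1,Y_2)\ne0$, write $E=f_1Y_1+f_2Y_2$ with holomorphic $f_i$. Then
$$\sum_iY_i(\chi\chi_\alpha f_i)=\chi\chi_\alpha\Big(1-\sum_if_i\operatorname{div}Y_i\Big)+d(\chi\chi_\alpha)(E_\alpha),$$
where $E_\alpha=\sum f_i\otimes Y_i\in\mathbb C\otimes\mathbb R^4$.

Since $V$ is totally real, multiplication $\mathbb C\otimes V\to\mathbb C^2$ is an isomorphism. Let $E_V$ be the preimage of $E$. The vector $\Phi_\alpha E_\alpha$ is a contraction of $Y_1\wedge Y_2$, and it equals $\Phi_\alpha E_V$ when $Y_1,Y_2\in V$. So $\Phi_\alpha(E_\alpha-E_V)$ is negligible on $M$. The divergences are negligible by Lemma 2.2. Summing as in (2) gives $\int1\,d\nu=0$, a contradiction. ∎

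**Theorem 2.10.** *If an infinite minimal set $M$ of a Schottky group $\Gamma$ meets $N(\Gamma)$, then $K(\Gamma)$ has nonempty interior.*

*Proof.* We go through the possible types of $V$.

*Case 1: $r=1$.* By Lemma 2.9(1), the formula $\beta(v)=\operatorname{tr}(PA)$ for $(v,A)\in W$ defines a linear form on $V$. Then $A'v-Av'=\beta(v')v-\beta(v)v'=0$. This contradicts Proposition 2.8(2).

*Case 2: $r=2$ or $r=4$.* The set where $V$ is a complex subspace is closed and invariant. By Lemma 2.9(3) and minimality, it is all of $M$.

We claim that $b\in V$. This is clear for $r=4$. For $r=2$, take $e_2=ie_1$. Then $A_2e_2=iA_2e_1\equiv iA_1e_2=-A_1e_1$ modulo $V$, which proves the claim.

Take $Z=e^{p|z|^2/2}z$ in (2.5). The integrand is at least $e^{p|z|^2/2}(r+p|Pz|^2-C|Pz|)$. This is positive for large $p$, a contradiction.

*Case 3: $r=3$.* We first show, in the manner of Bony's maximum principle, that
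$$du|_{V(z)}=0\quad\text{if a smooth }u\text{ has a local maximum on }M\text{ at }z.\tag{2.6}$$
We may assume that the maximum is strict. Take $Z=(u-c)_+^2\nabla u$, cut off near $z$, with $c$ slightly below $u(z)$. The integrand in (2.5) is $2(u-c)_+|P\nabla u|^2+O((u-c)_+^2)$. If $P\nabla u(z)\neq0$, its integral is positive. This proves (2.6).

Let $z_0$ maximize $|z|$ on $M$. By (2.6), $V(z_0)=z_0^\perp$. Use coordinates $(\xi,s)\in z_0^\perp\times\mathbb R$ centered at $z_0$, so that $M\subset\{s\le-c|\xi|^2\}$.

Given $z_1=(\xi_1,s_1)\in M$ and $\xi_2$, both near the origin, minimize over $M$ the function
$$|\xi-\xi_2|+\tfrac12\big(|z-z_1|^2+\varepsilon^2\big)^{1/2}.$$
A minimum point lies within $2|\xi_1-\xi_2|+\varepsilon$ of $z_1$. There $V$ is nearly horizontal, so (2.6) forces $\xi=\xi_2$. Letting $\varepsilon\to0$, we see that $F(\xi)=\max\{s\mid(\xi,s)\in M\}$ is defined and Lipschitz near $0$.

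Take a point near $z_0$ with $s<F(\xi)$, and the complex line through it parallel to the complex line contained in $z_0^\perp$. On this line $s$ is constant, and $\{F>s\}$ is a small open set whose boundary lies in $M$. By the maximum principle, the point belongs to the polynomial hull of $M$, and hence to $K(\Gamma)$. Such points form a nonempty open set. ∎

## 3. Further results and the proofs of the main results

Until the end of the proof of Theorem 3.3, $\Gamma$ is a Schottky group with $\mathrm{Jac}\equiv1$, and $K=K(\Gamma)$. The maps $\gamma_1,\gamma_2,\dots$ are chosen independently and uniformly from a free basis of $\Gamma$ and its inverses. We write $\gamma_{n,k}=\gamma_n\circ\dots\circ\gamma_k$.

**Lemma 3.1.**

1. *If $z\in K$ and $\frac1n\log\|D\gamma_{n,1}(z)\|\to0$ with positive probability, then $z\in N(\Gamma)$.*
2. *If a probability measure on $K\times\mathbb P^1$ is invariant under the derivative action of $\Gamma$, then its projection to $K$ is carried by $N(\Gamma)$.*

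*Proof.* (1) Fix $\varepsilon>0$. For large $n$, with probability bounded below, $\|D\gamma_{k,1}(z)\|\le e^{\varepsilon n}$ for all $k\le n$. Since the determinants are $1$, all intermediate derivatives and their inverses are then at most $e^{2\varepsilon n}$.

An induction with Taylor's formula shows that $\gamma_{n,1}$ and its inverse are bounded on the balls of radius $e^{-7\varepsilon n}$ about $z$ and $\gamma_{n,1}(z)$. Their first two derivatives are thus at most $e^{20\varepsilon n}$ on the balls of half that radius.

By Kesten's theorem there are at least $e^{hn}$ such elements, where $h>0$ does not depend on $\varepsilon$. Put $c=h/24$ and take $\varepsilon\ll c$. The $1$-jets at $z$ lie in a ball of radius $Ce^{\varepsilon n}$ in $\mathbb R^{12}$. So exponentially many of the elements have jets within $e^{-cn}$ of each other.

Fix one such $\gamma$ and let $\gamma'$ run over the others. Then $\gamma^{-1}\gamma'\in\Gamma(B(z,e^{-cn/2}),\delta_0)$. A cyclic subgroup contains at most $4n+1$ elements of length at most $2n$. Hence two of these maps do not commute.

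(2) On each ergodic component, Birkhoff's theorem identifies the growth rate of a typical vector with the mean of $\log(|D\gamma_1v|/|v|)$. This mean vanishes by invariance and symmetry. The two Lyapunov exponents have sum zero, so both vanish. Now apply (1). ∎

**Theorem 3.2.** *The set $K$ has empty interior.*

*Proof.* Suppose not. Since $\Gamma$ preserves volume, a subgroup of finite index preserves a component $U$ of the interior. By Cartan's theorems, its closure $H$ in $\mathrm{Aut}(U)$ is a compact Lie group. Passing to finite index again, we may assume that $\Gamma$ is dense in $H$ and that $H$ is connected. It is not abelian.

*Step 1: linearization.* The domain $U$ is pseudoconvex. Let $p$ be a minimum point of an $H$-invariant smooth strictly plurisubharmonic exhaustion. The orbit $Hp$ is totally real.

This orbit is not a surface, since $\Omega$ would restrict to an exact, invariant, nowhere vanishing form on it. It is not a curve either. Indeed, the stabilizer of $p$ embeds in $\mathrm{SU}(2)$ and would preserve a real line. It would then be finite, and $H$ would be abelian.

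So $p$ is fixed, and the derivative $\varrho$ at $p$ identifies $H$ with $\mathrm{SU}(2)$. By Bochner's theorem there is an invertible germ $\varphi$ with $\gamma\circ\varphi=\varphi\circ\varrho(\gamma)$. Its Jacobian is $\mathrm{SU}(2)$-invariant, hence constant.

The largest ball on which $\varphi$ converges is mapped into $K$. So it has finite radius, say $1$. We shall extend $\varphi$ beyond this ball, which is the desired contradiction.

*Step 2: a boundary point in $N(\Gamma)$.* The radial limit $\varphi^*(\zeta)$ exists for almost every $\zeta\in S^3$. For each $s<1$, the law of $(\varphi^*(\zeta),\varphi(s\zeta))$ is $\Gamma$-invariant and gives no mass to the diagonal. As $s\to1$, the directions of these pairs yield an invariant measure on $K\times\mathbb P^1$. By Lemma 3.1(2), we can fix $\zeta$ with $z=\varphi^*(\zeta)\in N(\Gamma)$.

*Step 3: extension of the vector fields.* Take a non-commuting pair $a,b$ very close to the identity near $z$. The adjoint action of $\langle a,b\rangle$ on $\mathfrak{su}(2)$ is irreducible. So we can choose three conjugates $h_1,h_2,h_3$ of $a_j$, by words of length at most $2$, such that the vectors $\xi_i=\log\varrho(h_i)$ have a common length $s$ and determinant at least $cs^3$. Here $c$ is independent of $j$, and we take $j$ large.

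Iterate the substitution
$$(h_1,h_2,h_3)\mapsto([h_2,h_3],[h_3,h_1],[h_1,h_2]).$$
It replaces the matrix $(\xi_i)$ by a constant multiple of its cofactor matrix, with relative error $O(s)$. Taking cofactors twice multiplies a matrix by a scalar. So after $n$ steps the $\xi_i$ are still uniformly independent, with lengths at least $\exp(-C2^n)$. By (2.1), the corresponding maps lie in $\Gamma(B,\exp(-2^n))$ for a fixed ball $B$ centered at $z$.

For $\xi=\sum c_i\xi_i\in\mathfrak{su}(2)$, put $X_n(\xi)=\sum c_i\log h_i$. This field is bounded by $\exp(C2^n)$ on $\frac34B$. Fix $s_0$ close to $1$. On a small fixed ball about $\varphi(s_0\zeta)$ we have $h_i=\exp(\varphi_*\xi_i)$. There Lemma 2.2 gives
$$X_n(\xi)=\varphi_*\xi+O(\exp(-e^{c2^n})).$$
By the two-constants theorem, applied to $X_{n+1}-X_n$, the fields $X_n(\xi)$ converge on $\frac12B$. Call the limit $X(\xi)$, and extend $X$ complex linearly to $\mathfrak{sl}_2(\mathbb C)$. By analytic continuation, $D\varphi\cdot\xi=X(\xi)\circ\varphi$ near $[s_0,1)\zeta$.

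*Step 4: extension of $\varphi$.* Choose $\xi,\xi'\in\mathfrak{sl}_2(\mathbb C)$ with $\xi\zeta$ and $\xi'\zeta$ independent. The formula
$$\varphi(e^{u\xi}e^{u'\xi'}s\zeta)=e^{uX(\xi)}e^{u'X(\xi')}\varphi(s\zeta)$$
extends $\varphi$ to a ball about $s\zeta$ whose radius does not depend on $s$. So $\varphi$ extends across $\zeta$.

The set of points of $S^3$ across which $\varphi$ extends is open. By the functional equation, it is invariant under the dense group $\varrho(\Gamma)$. It is therefore all of $S^3$. ∎

**Theorem 3.3.** *The compact invariant set $Z=K\setminus N(\Gamma)$ is finite.*

We first show that the walk is uniformly expanding on $Z$. Let $\hat\nu$ be an ergodic stationary measure on $Z\times\mathbb P^1$. Its projection $\nu$ is invariant by (F2) and hyperbolic by Lemma 3.1(1).

If the growth rate of $\hat\nu$-typical vectors were not positive, these vectors would be stable for almost every sequence. Then $\hat\nu$ would be the graph of an invariant line field over $\nu$. It would be invariant, contrary to Lemma 3.1(2).

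So all these growth rates are positive. By compactness there is $n_0$ with $\mathbb E\log|D\gamma_{n_0,1}(z)v|\ge1$ for all $z\in Z$ and all unit vectors $v$. Expanding in a small exponent $s>0$ and iterating, we get
$$\mathbb E|D\gamma_{n,1}(z)v|^{-s}\le Ce^{-cn},\tag{3.1}$$
$$\mathbb E|\gamma_{n,1}(z)-\gamma_{n,1}(z')|^{-s}\le Ce^{-cn}|z-z'|^{-s}+C\qquad(z\ne z'\text{ in }Z).\tag{3.2}$$

For $z\in Z$ and a unit vector $v$, put $z_n=\gamma_{n,1}(z)$, $\lambda_n=|D\gamma_{n,1}(z)v|$ and $v_n=D\gamma_{n,1}(z)v/\lambda_n$. Define
$$\Phi_n(w)=\gamma_{n,1}(z+w/\lambda_n),\qquad\Psi_n(w)=\gamma_{n,1}^{-1}(z_n+w/\lambda_n).$$

**Lemma 3.4.** *For each $\eta>0$ there is $\rho>0$, independent of $z$ and $v$, such that each of the following has probability at least $1-\eta$.*

1. *$|\Phi_n-z_n|\le1$ on $\{|w|\le\rho\}$. Here $n$ is either a given integer or the first time at which $\lambda_n\ge A$, for a given $A\ge2$. In the latter case also $n\le\rho^{-1}\log A$.*
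2. *$|\Psi_n-z|\le1$ on $\{|w|\le\rho\}$ for all $n$.*

*Proof.* In unitary bases with first vector $v_k$, the derivatives are triangular with determinant of modulus one. Hence, for $j\ge k$,
$$\|(D\gamma_{j,k+1}(z_k))^{\pm1}\|\le CS_k\lambda_j/\lambda_k,\qquad S_k=\sum_{i\ge k}(\lambda_k/\lambda_i)^2.$$
Put $Q=\sum_{k\le n}S_k\lambda_k/\lambda_n$ and $Q'=\sum_kS_k^2/\lambda_k$.

Write the deviation $u_k$ of an orbit from $z_k$ as its linear part plus the propagated quadratic errors. For the orbit defining $\Phi_n$, induction gives $|u_k|\le2C\rho S_0\lambda_k/\lambda_n$, provided that $\rho S_0Q$ is small. For the orbit defining $\Psi_n$, backward induction gives $|u_k|\le2C\rho S_k/\lambda_k$, provided that $\rho Q'$ is small.

By (3.1) and the Cauchy–Schwarz inequality, $S_k$, $Q'$ and, for given $n$, also $Q$ have uniformly bounded moments of order $s/8$.

For the stopping time, (3.1) bounds the expected number of visits of $\log\lambda_k$ to any unit interval. The event $\{k\le n\}$ depends only on the past, and $S_k$ has bounded conditional moments. So $Q$ again has a bounded moment. Also $\mathbb E\,n=O(\log A)$ by (3.1). Markov's inequality completes the proof. ∎

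We call $T$ a *blow-up* of $K$ if it is a local Hausdorff limit of sets $(K-y_k)/\rho_k$, where $y_k\in Z$ and $\rho_k\to0$. Let $T$ be a blow-up and $v$ a unit vector. Lemma 3.4(1) with $A=1/\rho_k$ and Montel's theorem produce a holomorphic map $\Phi$ on a ball of uniform radius, with a uniform bound, such that
$$\Phi(0)\in Z,\qquad1\le|D\Phi(0)v|\le C,\qquad\Phi(T)\subset K.\tag{3.3}$$

**Lemma 3.5.** *No blow-up of $K$ contains both $\mathbb Rv$ and $(\mathbb R+i)v$ with $v\ne0$.*

*Proof.* Let $\Sigma_\theta=\{t\in\mathbb C\mid|\arg t|\le\theta/2\}$. Let $\mathcal H_\theta$ be the set of $(z,v)\in Z\times S^3$ for which there is a holomorphic germ $\psi$ with $\psi(0)=z$, $\psi'(0)=v$ and $\psi(\Sigma_\theta)\subset K$. Since $\Gamma$ is uniformly bounded on $K$, Cauchy's estimate and (3.1) show that $\mathcal H_{2\pi}=\emptyset$. It therefore suffices to prove two claims.

*Claim 1.* If the lemma fails, then $\mathcal H_\pi\ne\emptyset$.

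Dilates of blow-ups are blow-ups. So, for each small $\varepsilon$, (3.3) gives a disc $\psi_\varepsilon$ of uniform size, centered on $Z$, that maps the segments $\operatorname{Im}t=0$ and $\operatorname{Im}t=\varepsilon$ into $K$.

Apply Lemma 3.4(1) at $\psi_\varepsilon(0)$, in the direction of $\psi_\varepsilon'(0)$, with $A=1/\varepsilon$. We get $n=O(\log(1/\varepsilon))$ and words such that $t\mapsto\gamma_{n,1}\psi_\varepsilon(\varepsilon t)$ converges along a subsequence to an immersed germ $\psi$.

Let $K\subset B(0,R)$, and fix $\gamma\in\Gamma$. The subharmonic function $\log^+(|\gamma\gamma_{n,1}\psi_\varepsilon|/R)$ is at most $C_\gamma C^n$ and vanishes on both segments. At points between the segments with $|t|\le\varepsilon$, harmonic measure bounds it by $C_\gamma C^ne^{-c/\varepsilon}$, which tends to $0$. Thus $|\gamma\psi|\le R$ on a half-disc that does not depend on $\gamma$. This proves Claim 1.

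*Claim 2.* If $\theta\ge\pi$ and $\mathcal H_\theta\neq\emptyset$, then $\mathcal H_{\min(\theta+\pi/3,\,2\pi)}\ne\emptyset$.

Start the chain $(z_n,v_n)$ in $\mathcal H_\theta$. By Lemma 3.4(1), for large $n$ it lies with high probability in a compact subset of $\mathcal H_\theta$ given by germs of uniform size. Cesàro averaging therefore gives a stationary measure on $\mathcal H_\theta$. Its projection $\nu$ to $Z$ is invariant by (F2).

In the associated two-sided chain, the invariance of $\nu$ makes $z_0$ independent of the past maps. By the positivity of growth rates, $v_0$ is contracted along the reversed past. Since the walk is symmetric, we obtain the following. For $\nu$-almost every $z$ and almost every sequence, the stable line at $z$ contains a vector $v$ with $(z,v)\in\mathcal H_\theta$.

Fix such a $z$ and three independent sequences, with corresponding vectors $e_1,e_2,e_3$. By (3.1) they are pairwise independent over $\mathbb C$. We have
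$$\frac{\Omega(e_1,e_3)}{\Omega(e_2,e_3)}\cdot\frac{\Omega(e_2,e_1)}{\Omega(e_3,e_1)}\cdot\frac{\Omega(e_3,e_2)}{\Omega(e_1,e_2)}=-1.$$
So we may assume that the argument of the first ratio has absolute value at least $\pi/3$.

Along the third sequence, Lemma 3.4(1) almost surely gives a subsequential limit $\Phi$ of the $\Phi_n$. Its derivative is nonzero and kills $e_3$. Thus $D\Phi(0)w=\Omega(w,e_3)u$ for some $u\ne0$. Also, $\Phi$ maps $\Sigma_\theta e_1\cup\Sigma_\theta e_2$ into $K$ near $0$. Hence every blow-up of $K$ at $\Phi(0)$ contains
$$\big(\Omega(e_1,e_3)\Sigma_\theta\cup\Omega(e_2,e_3)\Sigma_\theta\big)u.$$
This is a sector of angle at least $\min(\theta+\pi/3,2\pi)$. Now (3.3) proves Claim 2. ∎

**Proof of Theorem 3.3.** Suppose that $Z$ is infinite.

*Step 1: a smallest infinite invariant set.* Let $M\subset Z$ be infinite, closed and invariant. Push forward by the walk the uniform measure on $n$ distinct points of $M$. Take a Cesàro limit of the laws of these random measures, and then let $n\to\infty$. By (3.2), applied to truncations of the kernel, we obtain a random probability measure $\mu$ on $M$ with stationary law and
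$$\mathbb E\iint|z-z'|^{-s}\,d\mu\,d\mu\le C.$$
The constant does not depend on $M$, and the condition is closed. So the intersection of a chain of such sets $M$ is infinite.

By Zorn's lemma we may choose $M$ so that all its proper closed invariant subsets are finite. The measure $\mathbb E\mu$ is stationary and non-atomic. There are only countably many finite orbits, so it has a non-atomic ergodic component $\nu$. Then $\operatorname{supp}\nu=M$.

*Step 2: arcs through every point.* A *$\rho$-arc* is a holomorphic map $\psi$ on $\{|t|<\rho\}$ with $|\psi'(0)|=1$, $|\psi-\psi(0)|\le1$ and $\psi((-\rho,\rho))\subset M$. Let $M_\rho$ be the compact set of centers of two $\rho$-arcs whose tangents satisfy $|\Omega(e,e')|\ge\rho$. By (F2), $\nu(M_{\rho_1})>0$ for some $\rho_1$.

Let $z$ be $\nu$-typical and let $v$ be any unit vector. Choose a sequence for which Lemma 3.4(2) holds with $\eta=1/2$ and $z_n\in M_{\rho_1}$ infinitely often. At these times one of the two tangents $e$ at $z_n$ satisfies $|\Omega(e,v_n)|\ge\rho_1/2$. Moreover,
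$$\Omega(D\Psi_n(0)e,v)=\Omega(e,v_n).$$
A limit of the maps $t\mapsto\Psi_n(te)$ is therefore an arc in $M$ through $z$, of uniform size, and uniformly transverse to $\mathbb Cv$. Apply this twice and pass to the closure. We get $M=M_\rho$ for some $\rho>0$.

*Step 3: a surface.* The set of tangents of $\rho$-arcs centered at $z$ is compact and depends upper semicontinuously on $z\in M$. By Baire's theorem it is continuous at some point $z_0$. Let $V_0$ be its real span at $z_0$.

Every blow-up $T$ of $M$ with centers in $M$ tending to $z_0$ is invariant under translation by $V_0$. By Lemma 3.5, $V_0$ contains no complex line, so it is a totally real $2$-plane. Since $\mathbb C^2=V_0\oplus iV_0$, the same lemma gives $T=V_0$.

Thus the secants of $M$ near $z_0$ are close to $V_0$. So $M$ is locally a Lipschitz graph, with small constant, over a closed subset of $V_0$. This subset is a neighborhood of the projection of $z_0$. Otherwise there would be arbitrarily small discs in its complement touching it near that point, and blowing up at the contact points would give $T\ne V_0$.

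Let $U$ be this neighborhood of $z_0$ in $M$. By Step 1, the set $F=M\setminus\Gamma U$ is finite, and $M\setminus F$ is a Lipschitz surface.

On the tangent planes of $U$, the argument of $\Omega$ is close to a constant $\theta$ modulo $\pi$. Since $\Gamma$ preserves $\Omega$, the form $\omega=\operatorname{Re}(e^{-i\theta}\Omega)$ orients $M\setminus F$. It defines there a positive invariant Radon measure $\mathfrak a$. By Step 2, $\mathfrak a$ is comparable to Euclidean area.

*Step 4: Stokes' theorem.* By (3.2), there is a compact set $Q\subset M\setminus F$ such that $\liminf_n\mathbb P(z_n\in Q)\ge1/2$ for every $z\in M\setminus F$. Invariance and Fatou's lemma give $\mathfrak a(M\setminus F)\le2\mathfrak a(Q)<\infty$.

Choose a primitive $\alpha$ of $\omega$ that vanishes on $F$. Let $\chi_\varepsilon$ be a cutoff that vanishes near $F$, equals $1$ outside the $\varepsilon$-neighborhood of $F$, and satisfies $|d\chi_\varepsilon|\le C/\varepsilon$. The forms $d\chi_\varepsilon\wedge\alpha$ are uniformly bounded, and their supports shrink to $F$. Hence
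$$0=\int_{M\setminus F}d(\chi_\varepsilon\alpha)\longrightarrow\mathfrak a(M\setminus F)>0,$$
a contradiction. ∎

We now prove the main results.

**Proof of Theorem 1.4.** Statement (1) follows from Theorem 3.2, because $K(\Gamma)$ can only grow when we pass to a subgroup.

For (2), each hypothesis implies $K_f=K_g$ by (F1). Suppose that $f$ and $g$ are independent. Take a Schottky group $\Gamma\subset\langle f,g\rangle$ with $\mathrm{Jac}\equiv1$. It preserves $K_f$.

The map $f$ has an uncountable uniformly hyperbolic set [Ka]. By Theorem 3.3, we can choose a point $z$ of this set that lies in $N(\Gamma)$ and has trivial stabilizer. Let $h_j\in\Gamma\setminus\{\mathrm{id}\}$ tend to the identity near $z$, and put $d_j=|h_j(z)-z|$. We may assume that $(h_j(z)-z)/d_j\to e$. Replacing $f$ by $f^{-1}$ if necessary, we have $e\notin E^s(z)$.

Let $\lambda_n$ be the norm of $Df^n$ on $E^u(z)$. Choose $n_j\to\infty$ such that $\varepsilon_j=\lambda_{n_j}d_j\to0$ and $\|Dh_j-I\|=o(\varepsilon_j)$ near $z$. In the coordinate $w=\lambda_{n_j}(\,\cdot-z)$, the maps $h_j^{\lfloor T/\varepsilon_j\rfloor}$ tend to the translation by $Te$, for each $T\in\mathbb R$.

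By uniform hyperbolicity, along a subsequence,
$$f^{n_j}(z+w/\lambda_{n_j})\to\psi(l(w)).$$
Here $l$ is a linear form with kernel $E^s(z)$, and $\psi$ is a limit of unit speed parametrizations $\psi_j:\mathbb C\to W^u(f^{n_j}z)$. Let $G^+$ be the Green function of $f$, and put
$$A=\psi^{-1}(K_f)=\{G^+\circ\psi=0\}.$$

Each point of $\partial A$ is a limit of points of $\psi_j^{-1}(K_f)$. Otherwise $G^+\circ\psi$ would be harmonic near that point, and would vanish there by the minimum principle. Since the $h_j$ preserve $K_f$, we get $\partial A+\mathbb Rl(e)\subset A$. So $A$ is a union of parallel lines.

The function $G^+\circ\psi$ has polynomial growth. By the Phragmén–Lindelöf principle, $A$ contains the strip between any two of its lines. Since $\psi$ is nonconstant, $A\neq\mathbb C$. So $A$ is a line, a strip or a half-plane, which contradicts (F4). ∎

**Proof of Theorem 1.2.** First let $\Gamma$ be a Schottky group with an infinite minimal set $M$. Theorem 3.3, applied to a Schottky subgroup with $\mathrm{Jac}\equiv1$, shows that $M$ meets $N(\Gamma)$. Theorem 2.10 then contradicts Theorem 1.4(1). So the theorem holds for Schottky groups.

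Next, every non-elementary group is non-dissipative. Indeed, an element $s$ with $|\mathrm{Jac}\,s|>1$ has infinite order and cannot reverse an axis. So $sf^n$ is loxodromic for large $n$ when $f$ is loxodromic, and we can take $\mathrm{Jac}\,f=1$.

It remains to treat a semigroup $G$ with a minimal set $L$. Choose pairwise independent $f_1,f_2,u\in G$, with $|\mathrm{Jac}\,f_1|>1$ unless $|\mathrm{Jac}|\equiv1$ on $G$. Replacing $f_1,f_2$ by powers, we may assume that $H=\langle f_1,f_2\rangle$ is a Schottky group whose limit set in the tree misses $u^\pm$. Let $F$ be the set of points of $L$ with finite $H$-orbit. It is $H$-invariant, and it is finite by (F3).

*Claim.* A Schottky group generated by $f_1,f_2$ and finitely many further elements of $G$ preserves a nonempty subset of $F$.

Give the generators positive weights for which the mean of $\log|\mathrm{Jac}|$ is nonnegative. A stationary measure on $L$ is invariant by (F2). Its support contains a minimal set of the group, which is finite by the first paragraph. This proves the claim.

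We deduce that $s(F)\cap F\ne\emptyset$ for every $s\in G$. Replacing $s$ by $sf_1^j$, we may assume that $s\{u^\pm\}\cap\{u^\pm\}=\emptyset$. For large $n$, the element $w=u^nsu^n$ is loxodromic, and its ends are close to $u^\pm$ but distinct from them.

The group $H$ acts freely and properly discontinuously on the ends outside its limit set, and it reverses no axis. So $u^\pm,w^\pm$ lie in four distinct $H$-orbits. They have neighborhoods whose $H$-translates are pairwise disjoint. By ping-pong, $\langle H,u^p,w^p\rangle$ is a Schottky group for all large $p$.

By the claim, two distinct large primes $p$ give the same invariant subset of $F$. This subset is preserved by $u$ and $w$, hence by $s$. So $s(F)\cap F\neq\emptyset$.

Finally, let $Y\subset(\mathbb C^2)^F$ be the Zariski closure of $\{(s(x))_{x\in F}\mid s\in G\}$. For $s\in G$ we have $s(Y)\subset Y$, hence $s(Y)=Y$. By what we have just proved, each irreducible component of $Y$ lies in a set $\{z_x=y\}$ with $x,y\in F$. The stabilizer of such a component has finite index in the group generated by $G$, and it fixes $y$. Thus $y\in L$ has a finite orbit, and $L$ is this orbit. ∎

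**Proof of Theorem 1.3.** Clearly (b) implies (c). Suppose that (a) holds and that there is a finite orbit. Take $f\in G_\tau$ with $|\mathrm{Jac}\,f|\ge1$. A power of $f$ fixes a point of the finite orbit lying in some $U_j$, and contracts distances near that point. This is impossible, so (a) implies (c).

Assume (c). Then $G_\tau$ is non-elementary. Otherwise it would lie in a virtually cyclic group, and a fixed point of one of its elements would have a finite orbit. By Theorem 1.2, every $G_\tau$-orbit in $\mathbb C^2$ is unbounded.

We use the filtration of [Su, Section 2]. For large $R$, the set $V_R^+=\{|y|>\max(R,|x|)\}$ is forward invariant and is attracted uniformly to $[0:1:0]$. The part of any $G_\tau$-orbit outside $V_R^+$ is bounded. So every orbit meets $V_R^+$.

The points of the line at infinity other than $[1:0:0]$ are mapped to $[0:1:0]$. Compositions of two or more of our maps have zero derivative there. Hence (a) holds with a single small ball about $[0:1:0]$.

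By compactness, from any given bounded set the walk enters $V_R^+$ within a bounded time, with probability bounded below. The Markov property gives (b).

For (1), the same argument applies to the inverse maps, which have the same finite orbits. If $f,g\in X_1^+$ have different values of $\alpha$, then $g^{-1}f$ adds a nonzero constant to $y$. So there is no finite orbit.

For (2), mean stability is an open condition. The tuples having a finite orbit of a given cardinality form a constructible subset of the irreducible parameter space. This subset misses the open set where $K_{f_1}\cap K_{f_2}=\emptyset$. That open set is nonempty, since we may conjugate $f_2$ by a large translation. So each of these countably many subsets has measure zero. ∎
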